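\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{\Large Submodular Functions Concentrate Under Negative Regression\\ but Not Under Negative Association}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine whether a monotone submodular function of binary random variables is concentrated around its expectation under the two standard notions of negative dependence. Under negative regression it is: we prove the Chernoff bounds for both tails, with the same constants as for sums of independent variables. Under negative association it is not: we construct $n$ negatively associated bits and a monotone submodular function with marginal values in $[0,1]$ that lies $\Omega(n)$ above its mean, and $\Omega(n)$ below it, each with probability at least $0.49$. The dimension-free bound previously known under either hypothesis, due to Duppala, Li, Luque, Srinivasan and Valieva \cite{DLLSV}, covers only the lower tail and is centered at the multilinear extension. Our construction also disproves the conjecture, originating with Mossel and stated by Pemantle and Peres \cite{PP}, that Lipschitz functions of negatively associated bits have Gaussian tails.
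\end{abstract}

\section{Introduction}

The Chernoff bounds say that a sum of independent bits with mean $\mu$ deviates from $\mu$ by a constant factor with probability $e^{-\Omega(\mu)}$, regardless of the number of summands. Two extensions are in constant use in randomized rounding. The bits may be negatively correlated instead of independent \cite{PS}, or the sum may be replaced by a monotone submodular function \cite{BLM,CVZ}. It is natural to ask for both extensions at once, and Qiu and Singla \cite{QS} raised the problem of proving submodular concentration under negative dependence.

Lower-tail bounds were first obtained for swap rounding \cite{CVZ} and pipage rounding \cite{HO}. Duppala, Li, Luque, Srinivasan and Valieva \cite{DLLSV} then gave a general result. Suppose that $X=(X_1,\ldots,X_n)$ satisfies negative association or negative regression, and that $f$ is non-negative, monotone and submodular with marginal values in $[0,1]$. They proved that
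\begin{equation}\label{eq:old}
\Pr[f(X)\le(1-\delta)\mu_0]\le\exp(-\mu_0\delta^2/2),
\end{equation}
where $\mu_0$ is the multilinear extension of $f$ evaluated at $\E X$. The true mean $\mu=\E f(X)$ is at least $\mu_0$ \cite{QS}, and it can be larger by a constant factor. For instance, pick one uniform element from each of $m$ large blocks and let $f$ count the blocks that are hit. Then $f(X)=m$, while $\mu_0\approx(1-1/e)m$. So there is no upper-tail analogue of \eqref{eq:old}, and \eqref{eq:old} does not tell us whether $f(X)$ is concentrated.

We settle this question for both hypotheses, and the two answers differ. Under negative regression, the full Chernoff bounds hold around the true mean.

\begin{theorem}\label{thm:nr}
Let $X\in\{0,1\}^n$ satisfy negative regression, let $f$ be a non-negative monotone submodular function with marginal values in $[0,1]$, and put $\mu=\E f(X)$. Then $\E e^{\lambda f(X)}\le\exp((e^\lambda-1)\mu)$ for every $\lambda\in\R$. Consequently,
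\begin{align*}
\Pr[f(X)\ge(1+\delta)\mu]&\le\left(\frac{e^{\delta}}{(1+\delta)^{1+\delta}}\right)^{\mu} &&\text{for }\delta>0,\\
\Pr[f(X)\le(1-\delta)\mu]&\le\left(\frac{e^{-\delta}}{(1-\delta)^{1-\delta}}\right)^{\mu}\le\exp(-\mu\delta^2/2) &&\text{for }0<\delta<1.
\end{align*}
\end{theorem}

Under negative association, even the weak law of large numbers fails.

\begin{theorem}\label{thm:na}
There is a constant $c_0>0$ such that the following holds for infinitely many $n$. There are a negatively associated vector $X\in\{0,1\}^n$ and a monotone submodular function $f$, with $f(0)=0$ and marginal values in $[0,1]$, such that $\mu=\E f(X)$ satisfies
\[
\Pr[f(X)\ge\mu+c_0n]\ge0.49\qquad\text{and}\qquad\Pr[f(X)\le\mu-c_0n]\ge0.49 .
\]
\end{theorem}

We make three comments. First, the moment bound in Theorem \ref{thm:nr} is optimal for every $\lambda$ and $\mu$. Its right-hand side is the moment generating function of a Poisson variable, which is approached by sums of independent bits. Since $\mu\ge\mu_0$, the case $\lambda<0$ implies \eqref{eq:old} under negative regression. To our knowledge, the theorem is new even for strongly Rayleigh measures.

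Second, the deviation in Theorem \ref{thm:na} has the largest possible order, because $0\le f\le n$. In particular $c_0n\le\mu\le n$, so both tail bounds of Theorem \ref{thm:nr} fail for the fixed value $\delta=c_0$. Thus $\mu_0$ cannot be replaced by $\mu$ in \eqref{eq:old} under negative association. The same is then true of the weaker notions of 1-negative association \cite{DLLSV} and weak negative regression \cite{QS}.

Third, the function in Theorem \ref{thm:na} is $1$-Lipschitz in the Hamming metric. In 2009, Mossel asked whether every $1$-Lipschitz function of negatively associated bits satisfies $\Pr[f-\E f\ge t]\le c_1\exp(-c_2t^2/n)$ for absolute constants $c_1,c_2>0$. This is Conjecture 1.2 of \cite{PP} and the main open question of \cite{GV}. Theorem \ref{thm:na} shows that it is false.

\paragraph{Techniques.}
For Theorem \ref{thm:nr} we condition on one well-chosen variable and use induction, as Feder and Mihail \cite{FM} and Garbe and Vondr\'ak \cite{GV} do. The induction would be easy if some variable were always non-negatively correlated with $f$, but we do not know this under negative regression. We prove instead that some variable has influence at least $-1/4$ times its largest marginal value. This suffices when $e^\lambda\le4$. For larger $\lambda$ we choose a variable whose mean does not decrease under the exponential tilt by $f$. If there is none, the tilted mean of $f$ is at most $2\mu$, and the bound follows directly.

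For Theorem \ref{thm:na} we mix two negatively associated distributions. The mixture is negatively associated as long as, in every partition of the variables into two sides, one side has the same law under both distributions. We build such a pair from two cosets of a linear code that has sparse generators. Each coordinate of a codeword is stored in the parity of the number of balls in an urn, and is masked by a few key bits. Negatively correlated Gaussian noise in the ball counts outweighs the local dependence created by the generators, while leaving the parities readable. Finally, we need a submodular function that separates the cosets. For this we take the code from a good quantum LDPC code \cite{PK,LZ}, using the small-set expansion proved by Hopkins and Lin \cite{HL}. This is the only deep result we quote. Cosets that look alike locally underlie the sum-of-squares lower bounds of \cite{DFHT,HL}, and the clustering of approximate codewords that we use is also the key property in \cite{ABN}.

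\paragraph{Applications.}
Theorem \ref{thm:nr} applies to every strongly Rayleigh measure \cite{BBL}. Examples include weighted random spanning trees, determinantal measures, and independent bits conditioned on their sum. Suppose that such a measure is used to choose the sets in a coverage problem with $\ell$ demographic groups, as in the fair coverage problem of \cite{DLLSV}. The number of covered elements of each group is a monotone submodular function. If every set contains at most $k$ elements of each group, and every group has expected coverage at least $\mu$, then for $0<\delta<1$ all groups are covered to within a factor $1\pm\delta$ of their expectations with probability at least $1-2\ell\exp(-\delta^2\mu/(3k))$. We give a similar consequence for read-$k$ families in Section \ref{sec:readk}.

\paragraph{Related Work.}
The proof of \eqref{eq:old} compares $X$ with an independent vector having the same marginals, as do the dominance results of \cite{CV,QS}. Such comparisons naturally lead to the center $\mu_0$.

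Concentration around the true mean has been studied for Lipschitz functions. Pemantle and Peres \cite{PP} proved bounds for strongly Rayleigh measures with variance proxy of order $\E\sum_iX_i$. Adamczak and Polaczyk \cite{AP} treated weighted Hamming metrics under the stochastic covering property, and proved a convex distance inequality for independent bits conditioned on their sum. Under negative regression, Garbe and Vondr\'ak \cite{GV} repaired an argument of Dubhashi and Ranjan \cite{DR} and obtained the bound $\exp(-2t^2/n)$ for monotone Lipschitz functions. For a submodular function, $\mu$ can be far smaller than both $n$ and $\E\sum_iX_i$.

\section{Preliminaries}

\subsection{Notions of Negative Dependence}

For $X\in\{0,1\}^n$ and $I\subseteq[n]$, write $X_I=(X_i)_{i\in I}$ and $X_{-i}=X_{[n]\setminus\{i\}}$.

\paragraph{Negative Association.}
The vector $X$ is negatively associated if $\Cov(g_1(X_I),g_2(X_J))\le0$ whenever $I$ and $J$ are disjoint and $g_1,g_2$ are non-decreasing. It is enough to check this when $I$ and $J$ partition $[n]$.

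\paragraph{Negative Regression.}
The vector $X$ satisfies negative regression if, whenever $I$ and $J$ are disjoint and $g$ is non-decreasing, the map $y\mapsto\E[g(X_I)\mid X_J=y]$ is non-increasing on the support of $X_J$. This property passes to the law of $X_{-i}$ given $X_i$. It implies that, for non-constant $X_i$ and non-decreasing $g$,
\begin{equation}\label{eq:wnr}
\E[g(X_{-i})\mid X_i=1]\le\E[g(X_{-i})\mid X_i=0].
\end{equation}
Our proofs use only \eqref{eq:wnr}, for $X$ and for its conditionings on sets of coordinates.

\subsection{Submodular Functions}

The marginal value $\partial_if(x)$ of $f:\{0,1\}^n\to\R$ is the value of $f$ with $x_i$ set to $1$, minus its value with $x_i$ set to $0$. The function $f$ is submodular if $\partial_i\partial_jf\le0$ for all $i\ne j$. We call $f$ \emph{admissible} if it is non-negative and submodular and $0\le\partial_if\le1$ for all $i$. Changing one coordinate at a time shows that an admissible $f$ satisfies
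\begin{equation}\label{eq:sub}
f(y)\le f(x\vee y)\le f(x)+\sum_iy_i\,\partial_if(x),\qquad\qquad\sum_ix_i\,\partial_if(x)\le f(x).
\end{equation}

\subsection{Expanding Codes}\label{sec:codes}

We write $|y|$ for Hamming weight and $\dist$ for Hamming distance. A matrix is \emph{$d$-sparse} if each row and each column has at most $d$ non-zero entries. The following result is used only in Section \ref{sec:na}. In the notation of \cite{HL}, we have $G=\delta_0$, $H=\delta_1$ and $\rho=\min(\rho_1,\rho_2)$.

\begin{theorem}[{Hopkins and Lin \cite[Definition 1.2 and Theorem 1.3]{HL}}]\label{thm:hl}
There are constants $d\in\mathbb{N}$ and $\rho\in(0,1)$ such that, for infinitely many $N$, there are $d$-sparse matrices $G,H$ over $\F_2$ with $\im G\subsetneq\ker H\subseteq\F_2^N$ and the following property. Every $y\in\F_2^N$ with $|y|\le\rho N$ satisfies
\[
|Hy|\ge\rho\dist(y,\im G)\qquad\text{and}\qquad|G^{\top}y|\ge\rho\dist(y,\im H^{\top}).
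\]
\end{theorem}

Given such matrices, put $C=\im G$ and fix $s\in\ker H\setminus C$. We need three consequences.
\begin{itemize}
\item[(C1)] We always have $|Hy|\le d\dist(y,C)$. If $\dist(y,C)\le\rho N$, then $|Hy|\ge\rho\dist(y,C)$.
\item[(C2)] $\dist(s,C)>\rho N$.
\item[(C3)] If $z\in C^\perp$ and $\langle z,s\rangle=1$, then $|z|>\rho N$.
\end{itemize}
For (C1), replace $y$ by a lightest element of $y+C$. Then (C2) follows from $Hs=0$ and $s\notin C$. For (C3), a vector $z\in C^\perp=\ker G^\top$ of weight at most $\rho N$ lies in $\im H^\top$, and is therefore orthogonal to $s$.

\section{Submodular Chernoff Bounds Under Negative Regression}

Throughout this section, $X$ satisfies negative regression.

\subsection{Choosing a Variable}

For non-constant $X_i$, define the influence of $X_i$ on a function $g$ by
\[
\Delta_i(g)=\E[g(X)\mid X_i=1]-\E[g(X)\mid X_i=0].
\]
Fix $a_1,\ldots,a_n\ge0$ and put $\ell(x)=\sum_ia_ix_i$. We say that $g$ is \emph{$a$-bounded} if $0\le\partial_ig\le a_i$ for all $i$. In that case $\ell-g$ is also $a$-bounded. An index $i$ is \emph{live} if $a_i\Var(X_i)>0$. For every $g$ we have
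\begin{equation}\label{eq:cov}
\Cov(g(X),\ell(X))=\sum_{i\text{ live}}a_i\Var(X_i)\,\Delta_i(g).
\end{equation}
Our first lemma is a weighted form of the argument of Garbe and Vondr\'ak \cite{GV}.

\begin{lemma}\label{lem:var}
If $g$ is $a$-bounded, then $\Var(g(X))\le\sum_ia_i^2\Var(X_i)$.
\end{lemma}
\begin{proof}
We use induction on $n$. If no index is live, then $g(X)$ is constant. Otherwise, \eqref{eq:cov} and $\Var(\ell(X))\ge0$ give a live $i$ with $\Delta_i(\ell)\ge0$. Let $g_0$ be $g$ with $x_i$ set to $0$. By \eqref{eq:wnr},
\[
\E[g(X)\mid X_i=1]\le a_i+\E[g_0(X_{-i})\mid X_i=1]\le a_i+\E[g(X)\mid X_i=0],
\]
so $\Delta_i(g)\le a_i$. The same bound for $\ell-g$ gives $\Delta_i(g)\ge\Delta_i(\ell)-a_i\ge-a_i$. Applying the induction hypothesis conditionally on $X_i$, we get
\[
\Var(g(X))=\Delta_i(g)^2\Var(X_i)+\E\Var(g(X)\mid X_i)\le a_i^2\Var(X_i)+\sum_{j\ne i}a_j^2\,\E\Var(X_j\mid X_i).
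\]
The lemma follows because $\E\Var(X_j\mid X_i)\le\Var(X_j)$.
\end{proof}

This proof found an index with $\Delta_i(g)\ge-a_i$. The variance bound lets us gain a factor of four.

\begin{lemma}\label{lem:quarter}
If $g$ is $a$-bounded and some index is live, then some live $i$ has $\Delta_i(g)\ge-a_i/4$.
\end{lemma}
\begin{proof}
With all functions evaluated at $X$, Lemma \ref{lem:var} for $\ell-g$ gives
\[
4\Cov(g,\ell)=\Var(\ell+g)-\Var(\ell-g)\ge-\sum_ia_i^2\Var(X_i).
\]
By \eqref{eq:cov}, this says that $\sum_{i\text{ live}}a_i\Var(X_i)\,(4\Delta_i(g)+a_i)\ge0$.
\end{proof}

\subsection{Proof of Submodular Concentration}

The following inequality is what turns Lemma \ref{lem:quarter} into an inductive step.

\begin{claim}\label{clm:calc}
If $-1<c\le3$, $0\le a\le1$ and $0\le D\le5a/4$, then $(1+c)^ae^{-cD}\le1+c(a-D)$.
\end{claim}
\begin{proof}
The left side is convex in $(a,D)$ and the right side is affine. So it suffices to check the vertices $(0,0)$, $(1,0)$ and $(1,5/4)$. Equality holds at the first two. At the third we need $\psi(c)\ge0$, where $\psi(c)=\log(1-c/4)+5c/4-\log(1+c)$. Now $\psi(0)=0$, and
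\[
\psi'(c)=\frac{5c(3-c)}{4(4-c)(1+c)}
\]
is negative on $(-1,0)$ and non-negative on $[0,3]$.
\end{proof}

\begin{lemma}\label{lem:mgf}
Let $f$ be admissible, let $\lambda\in\R$, and put $c=e^\lambda-1$ and $\mu=\E f(X)$. Then $Z=\E e^{\lambda f(X)}$ satisfies $\log Z\le c\mu$.
\end{lemma}
\begin{proof}
We use induction on $n$. Since $\lambda\le c$ and $f(0)\ge0$, we may subtract $f(0)$ and assume that $f(0)=0$. This also settles the case $n=0$. If some $X_i$ is constant, we substitute its value and apply the induction hypothesis. So assume that $p_i=\E X_i\in(0,1)$ for all $i$. Put $a_i=\partial_if(0)\in[0,1]$. By submodularity, $f$ is $a$-bounded. We may assume that some $a_i$ is positive, since otherwise $f=0$.

We first record what conditioning on an arbitrary index $i$ gives. Write $p=p_i$ and $a=a_i$. Let $f_0$ be $f$ with $x_i$ set to $0$, and let $f_1$ be $f-a$ with $x_i$ set to $1$. Both are admissible, and $f_1\le f_0$. Put $m_b=\E[f_b(X_{-i})\mid X_i=b]$ and $D=m_0-m_1$. By \eqref{eq:wnr}, we have $m_1\le\E[f_0(X_{-i})\mid X_i=1]\le m_0$. Hence
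\begin{equation}\label{eq:D}
D=a-\Delta_i(f)\ge0\qquad\text{and}\qquad\mu=m_0+p(a-D).
\end{equation}
By the induction hypothesis, the numbers $Z_b=\E[e^{\lambda f(X)}\mid X_i=b]$ satisfy
\begin{equation}\label{eq:ind}
\log Z_0\le cm_0\qquad\text{and}\qquad\log Z_1\le\lambda a+c(m_0-D).
\end{equation}

\emph{Case 1: $c\le3$.} Choose $i$ by Lemma \ref{lem:quarter}, so that $D\le5a/4$. Then \eqref{eq:ind}, Claim \ref{clm:calc} and \eqref{eq:D} give
\[
Z\le e^{cm_0}\left(1-p+p(1+c)^ae^{-cD}\right)\le e^{cm_0}\bigl(1+cp(a-D)\bigr)\le e^{c\mu}.
\]

For the remaining cases, let $Y$ be independent of $X$ with $\Pr[Y=x]=e^{\lambda f(x)}\Pr[X=x]/Z$, and put $q_i=\E Y_i\in(0,1)$.

\emph{Case 2: $c>3$ and $q_i\ge p_i$ for some $i$.} Choose this $i$ and write $q=q_i$. We have $q=pZ_1/Z$ and $1-q=(1-p)Z_0/Z$. By \eqref{eq:ind} and the concavity of the logarithm,
\begin{align*}
\log Z&=q\log\frac{pZ_1}{q}+(1-q)\log\frac{(1-p)Z_0}{1-q}\\
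&\le c(m_0-qD)+q\log\frac{pe^{\lambda a}}{q}+(1-q)\log\frac{1-p}{1-q}\\
&\le c(m_0-qD)+\log(1-p+pe^{\lambda a}).
\end{align*}
The last logarithm is at most $p(e^{\lambda a}-1)\le cpa$, and $qD\ge pD$. So $\log Z\le c\mu$ by \eqref{eq:D}.

\emph{Case 3: $c>3$ and $q_i<p_i$ for all $i$.} We use a version of the standard correlation-gap argument (see \cite{CCPV}). The function $\partial_if$ is non-increasing and does not depend on $x_i$, so \eqref{eq:wnr} gives $p_i\,\E\partial_if(X)\le\E[X_i\partial_if(X)]$. Using both parts of \eqref{eq:sub}, we obtain
\[
\E f(Y)\le\mu+\sum_iq_i\,\E\partial_if(X)\le\mu+\E\sum_iX_i\partial_if(X)\le2\mu .
\]
By Jensen's inequality, $1/Z=\E e^{-\lambda f(Y)}\ge e^{-2\lambda\mu}$. Finally, $2\lambda=2\log(1+c)\le c$ for $c\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nr}]
The moment bound is Lemma \ref{lem:mgf}. The two tail bounds follow from Markov's inequality for $e^{\lambda f(X)}$, with $e^\lambda=1+\delta$ and $e^\lambda=1-\delta$ respectively. The last inequality in the theorem holds because $(1-\delta)\log(1-\delta)\ge-\delta+\delta^2/2$.
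\end{proof}

\subsection{Concentration of Read-$k$ Families}\label{sec:readk}

Functions $f_1,\ldots,f_m$ form a read-$k$ family if no variable affects more than $k$ of them \cite{GLSS}. For submodular families, \cite{DLLSV} bounds the lower tail relative to the mean under independence. For monotone families under negative regression, we obtain both tails around the true mean.

\begin{corollary}
Let $X$ satisfy negative regression, and let $f_1,\ldots,f_m:\{0,1\}^n\to[0,1]$ be a read-$k$ family of monotone submodular functions. Put $\mu=\sum_j\E f_j(X)$. Then, for $0<\delta<1$,
\[
\Pr\Bigl[\bigl|\textstyle\sum_jf_j(X)-\mu\bigr|\ge\delta\mu\Bigr]\le2\exp\bigl(-\delta^2\mu/(3k)\bigr).
\]
\end{corollary}
\begin{proof}
The function $\frac1k\sum_jf_j$ is admissible. Apply Theorem \ref{thm:nr}, and use $(1+\delta)\log(1+\delta)-\delta\ge\delta^2/3$ for $0<\delta<1$.
\end{proof}

\section{Failure of Concentration Under Negative Association}\label{sec:na}

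\subsection{A Negatively Associated Urn Model}

Independent balls thrown into bins give negatively associated loads \cite{DR}. We need a variant in which the balls of one urn may appear in a strongly dependent way.

\begin{definition}\label{def:urn}
An \emph{urn model} with parameters $\epsilon\in(0,1/2)$ and $L\ge1$ consists of a finite set of bins, partitioned into urns. Every urn with more than one bin has $L$ \emph{permanent} balls. Every urn $u$ also has a finite set $O_u$ of \emph{optional} balls. Each optional ball $\ell$ comes with a smooth function $p_\ell:\R^m\to[\epsilon,1-\epsilon]$ whose first and second derivatives are bounded.

To sample from the model, draw a standard Gaussian vector $\omega\in\R^m$. Given $\omega$, each optional ball $\ell$ is present independently with probability $p_\ell(\omega)$. Permanent balls are always present. Each present ball independently falls into a uniform bin of its urn. The output is the vector $X$, where $X_a$ is the indicator that bin $a$ is non-empty.
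\end{definition}

\begin{lemma}\label{lem:urn}
The output of an urn model is negatively associated if the following hold for all $\omega,\omega'\in\R^m$.
\begin{itemize}
\item[(i)] $\langle\nabla p_\ell(\omega),\nabla p_{\ell'}(\omega')\rangle\le0$ whenever $\ell$ and $\ell'$ belong to different urns.
\item[(ii)] $\sum_{\ell\in O_u}\|\nabla p_\ell(\omega)\|_2\le\epsilon\sqrt L$ for every urn $u$ with more than one bin.
\end{itemize}
\end{lemma}

The proof is an interpolation argument and is given in Appendix \ref{app:urn}.

\subsection{Hiding a Coset}

Fix $N$, $G$, $H$, $C$ and $s$ as in Section \ref{sec:codes}. We now construct a negatively associated vector that encodes, up to a small error, a word of $C$ or a word of $s+C$ with equal probability.

\begin{lemma}\label{lem:embed}
For every $\eta>0$ there is a constant $R=R(d,\rho,\eta)$ with the following property. There are an integer $n\in[N,RN]$, an $R$-sparse matrix $T\in\F_2^{N\times n}$, and a random pair $(\theta,X)$ such that $\theta$ is a uniform bit, $X\in\{0,1\}^n$ is negatively associated, and
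\[
\E[\dist(TX+\theta s,\,C)\mid\theta]\le\eta N .
\]
\end{lemma}

We first give the construction, and then verify its properties in three claims.

\paragraph{Keys.}
Take a graph on $[N]$ of maximum degree at most $2\lceil2/\rho^2\rceil$ in which any two disjoint sets of size at least $\rho N$ are joined by an edge. To see that one exists, join $i$ to $\pi(i)$ for $\lceil2/\rho^2\rceil$ independent uniform permutations $\pi$, and discard loops and repeated edges. For a fixed pair of sets $S,S'$, one permutation has $\pi(S)\cap S'=\emptyset$ with probability at most $(1-\rho)^{\rho N}\le e^{-\rho^2N}$. So the construction fails with probability at most $3^Ne^{-2N}<1$.

Let $\mathcal K$ consist of the edges of this graph and all singletons $\{i\}$. We call its members \emph{keys}. Let $\mathcal G$ be the list of supports of the non-zero columns of $G$, and let $\mathcal E=\mathcal G\sqcup\mathcal K$. Put $b=d+1+2\lceil2/\rho^2\rceil$. Every member of $\mathcal E$ has at most $b$ elements, and every $i\in[N]$ lies in at most $b$ members of $\mathcal E$.

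\paragraph{Gaussian variables.}
Define a graph $\Gamma$ on $[N]\sqcup\mathcal K$ as follows. Distinct $i,j\in[N]$ are adjacent if some member of $\mathcal E$ contains both, and a key is adjacent to each of its elements. All degrees in $\Gamma$ lie in $[1,b^2]$. The standard Gaussian vector $\omega$ has one coordinate $\gamma_e$ for each $e\in\mathcal E$ and one coordinate $\zeta_{uv}$ for each arbitrarily oriented edge $uv$ of $\Gamma$. Put $\zeta_{vu}=-\zeta_{uv}$ and $Z_u=\sum_{v\sim u}\zeta_{uv}$. Then
\begin{equation}\label{eq:Z}
\langle\nabla Z_u,\nabla Z_v\rangle=-1\qquad\text{whenever }u\sim v.
\end{equation}

\paragraph{Urns.}
The construction has real parameters $\alpha\in(0,1)$ and $\epsilon\in(0,1/2)$, and positive integer parameters $K,L,r$ with $L$ even. Put $M=b/\alpha^2$. Let $\tau:\R\to[-1,1]$ be smooth, odd and non-decreasing, with $\tau(t)=1$ for $t\ge\alpha$ and $\tau'\le2/\alpha$. Put $\sigma=\frac12+(\frac12-\epsilon)\tau$. Let $\theta$ be a uniform bit independent of $\omega$, and define
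\[
w_i=(-1)^{\theta s_i}\prod_{e\in\mathcal E:\,i\in e}\tau(\gamma_e)\qquad(i\in[N]).
\]
Given $\theta$, let $X$ be the output of the following urn model.
\begin{itemize}
\item Each key $k$ has an urn with one bin, also called $k$, and one optional ball, with
\[
p_k=\sigma(\alpha Z_k-\gamma_k).
\]
\item Each $i\in[N]$ has an urn with $r$ bins, $L$ permanent balls, and $4K+2$ optional balls, with
\[
p_{i,\ell}=\sigma\bigl(MZ_i-\ell-(-1)^\ell w_i/2\bigr)\qquad(\ell=-2K,\ldots,2K+1).
\]
\end{itemize}
The number of bins is $n=rN+|\mathcal K|$. Define $T$ by
\[
(Tx)_i=\sum_{a\text{ in urn }i}x_a+\sum_{k\in\mathcal K:\,i\in k}x_k\pmod 2 .
\]
With $R=r+b$, the matrix $T$ is $R$-sparse and $N\le n\le RN$.

\begin{claim}\label{clm:cond}
If $L$ is large enough in terms of $b,\alpha,K,\epsilon$, then $X$ is negatively associated conditionally on each value of $\theta$.
\end{claim}
\begin{proof}
We check the hypotheses of Lemma \ref{lem:urn}. Each $\|\nabla p_{i,\ell}\|_2$ is bounded in terms of $b$ and $\alpha$, so (ii) holds for large $L$.

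Since $\sigma'\ge0$, it suffices to check (i) for the arguments of $\sigma$. Distinct urns that are not adjacent in $\Gamma$ depend on disjoint coordinates of $\omega$, so the inner product is zero. For adjacent urns, note that each $Z_u$ depends only on $\zeta$, that each $w_i$ depends only on at most $b$ coordinates of $\gamma$, and that $|\partial w_i/\partial\gamma_e|\le2/\alpha$ everywhere. By \eqref{eq:Z}, the inner product for adjacent $i,j\in[N]$ is at most
\[
-M^2+\tfrac14\,b\,(2/\alpha)^2=-M^2+M\le0 .
\]
For a key $k$ and $i\in k$, it is at most $-M\alpha+1/\alpha\le0$.
\end{proof}

\begin{claim}\label{clm:hide}
For every partition $I\sqcup J$ of the bins, at least one of $X_I$ and $X_J$ is independent of $\theta$.
\end{claim}
\begin{proof}
Let $\mathcal K_I$ and $\mathcal K_J$ be the sets of keys whose bins lie in $I$ and in $J$. Write $\mathbf 1_e\in\F_2^N$ for the indicator vector of $e$. We first show that $s$ lies in at least one of the spaces
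\[
C+\operatorname{span}\{\mathbf 1_k:k\in\mathcal K_I\},\qquad C+\operatorname{span}\{\mathbf 1_k:k\in\mathcal K_J\}.
\]
Suppose not. Then there are $z,z'\in C^\perp$ with $\langle z,s\rangle=\langle z',s\rangle=1$ such that $z$ is orthogonal to the first space and $z'$ to the second. In particular, no key $k$ has $\langle z,\mathbf 1_k\rangle=\langle z',\mathbf 1_k\rangle=1$. Since singletons are keys, $z$ and $z'$ have disjoint supports. By (C3), both supports have more than $\rho N$ elements, so some edge $k\in\mathcal K$ joins them. This key has $\langle z,\mathbf 1_k\rangle=\langle z',\mathbf 1_k\rangle=1$, a contradiction.

By symmetry, assume that $s=\sum_{e\in\mathcal F}\mathbf 1_e$ for some $\mathcal F\subseteq\mathcal G\sqcup\mathcal K_I$. Negate the coordinates $\gamma_e$ with $e\in\mathcal F$. This preserves the law of $\omega$, fixes every $Z_u$, and multiplies $w_i$ by $(-1)^{s_i}$, because $\tau$ is odd. If we flip $\theta$ at the same time, then all the $p_{i,\ell}$, and all the $p_k$ with $k\in\mathcal K_J$, are unchanged. These numbers determine the law of $X_J$ given $(\theta,\omega)$. Hence $X_J$ has the same law under $\theta=0$ and $\theta=1$.
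\end{proof}

For $e\in\mathcal E$, let $\xi_e$ be the indicator of $\gamma_e<0$. Put $y=\sum_{e\in\mathcal G}\xi_e\mathbf 1_e\in C$.

\begin{claim}\label{clm:decode}
For every $i\in[N]$,
\begin{equation}\label{eq:err}
\Pr[(TX+\theta s)_i\ne y_i\mid\theta]\le(4b+4)\alpha+\frac{M^2b^2}{4K^2}+(4K+2+b)\epsilon+\frac{(L+4K+2)^2}{r}.
\end{equation}
\end{claim}
\begin{proof}
Consider the following four bad events.
\begin{itemize}
\item[(E1)] Some $e\in\mathcal E$ containing $i$ has $|\gamma_e|\le\alpha$, or some key $k$ containing $i$ has $|\gamma_k|\le\alpha(1+|Z_k|)$, or $MZ_i$ is within $\alpha$ of $\mathbb Z+\frac12$.
\item[(E2)] $|MZ_i|>2K$.
\item[(E3)] In urn $i$, or in the urn of a key containing $i$, an optional ball with probability $\epsilon$ is present or an optional ball with probability $1-\epsilon$ is absent.
\item[(E4)] Two balls of urn $i$ fall into the same bin.
\end{itemize}
The first two alternatives in (E1) have probability at most $b\alpha$ and $3b\alpha$, since $\Pr[|\gamma_e|\le t]\le t$ and $Z_k$ is independent of $\gamma_k$ with $\E|Z_k|\le\sqrt2$. The density of $MZ_i$ is unimodal and at most $1$, so its sum over any translate of $\mathbb Z$ is at most $2$. The third alternative therefore has probability at most $4\alpha$. This gives the first term of \eqref{eq:err}. The other three terms bound (E2) by Chebyshev's inequality, and (E3) and (E4) by union bounds.

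Suppose that none of these events occurs. Then $X_k=\xi_k$ for every key $k$ containing $i$. Also $w_i=(-1)^{v}$, where $v=\theta s_i+\sum_{e\in\mathcal E:\,i\in e}\xi_e$. The optional ball $\ell$ of urn $i$ is present exactly when $MZ_i$ exceeds the threshold $\ell+(-1)^\ell w_i/2\in\mathbb Z+\frac12$.

If $w_i=1$, then balls $2j$ and $2j+1$ have the same threshold, so an even number of optional balls is present. If $w_i=-1$, then balls $2j-1$ and $2j$ have the same threshold. This pairs up all optional balls except $-2K$ and $2K+1$. Since $|MZ_i|\le2K$, the first of these is present and the second is absent, so an odd number of optional balls is present. As $L$ is even and no two balls collide, the number of non-empty bins in urn $i$ is congruent to $v$ modulo $2$ in both cases. Adding the key bits gives $(TX)_i=\theta s_i+y_i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:embed}]
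Choose $\alpha$, then $K$, then $\epsilon$, so that each of the first three terms in \eqref{eq:err} is at most $\eta/4$. Next choose an even $L$ as in Claim \ref{clm:cond}. Finally choose $r$ so that the last term is at most $\eta/4$. These choices depend only on $d$, $\rho$ and $\eta$. Summing \eqref{eq:err} over $i$ gives the required bound on the distance.

Let $I\sqcup J$ be a partition of the bins, and let $g_1=g_1(X_I)$ and $g_2=g_2(X_J)$ be non-decreasing. Then
\[
\Cov(g_1,g_2)=\E\Cov(g_1,g_2\mid\theta)+\Cov\bigl(\E[g_1\mid\theta],\E[g_2\mid\theta]\bigr).
\]
The first term is non-positive by Claim \ref{clm:cond}, and the second is zero by Claim \ref{clm:hide}. So $X$ is negatively associated.
\end{proof}

\subsection{A Submodular Function That Separates the Cosets}

For small $\eta$, Lemma \ref{lem:embed} and (C2) already show that the Lipschitz function $x\mapsto\dist(Tx,C)$ is not concentrated. To obtain a submodular example, we first find a separating function whose second differences have bounded row sums. We then add a quadratic function of small variance to make it submodular.

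Put $\beta=\rho^2/4$ and apply Lemma \ref{lem:embed} with $\eta=\beta/(10^4d)$. Assume that $N\ge8R/\rho$. For $x\in\{0,1\}^n$, let $S(x)=|HTx|$, and define
\[
\phi(t)=\frac{\max(\beta N-t,0)^2}{N},\qquad
h(x)=\begin{cases}\phi(S(x))&\text{if }\dist(Tx,C)\le\rho N/2,\\0&\text{otherwise.}\end{cases}
\]
The matrix $HT$ is $q$-sparse with $q=dR$. For distinct $a,a'\in[n]$, put $\kappa_{aa'}=2q$ if some row of $HT$ is non-zero in both columns $a$ and $a'$, and put $\kappa_{aa'}=2q^2/N$ otherwise. With $W=4q^3$, every $a$ satisfies
\begin{equation}\label{eq:rows}
\sum_{a'\ne a}\kappa_{aa'}\le2q\cdot q^2+2q^2n/N\le W .
\end{equation}

\begin{claim}\label{clm:smooth}
For all distinct $a,a'$, we have $|\partial_ah|\le q$ and $|\partial_a\partial_{a'}h|\le\kappa_{aa'}$ everywhere on $\{0,1\}^n$.
\end{claim}
\begin{proof}
If $h(x)\ne0$, then $\dist(Tx,C)\le\rho N/2$ and $S(x)<\beta N$. By (C1), it follows that $\dist(Tx,C)<\rho N/4$. Changing two coordinates of $x$ changes this distance by at most $2R\le\rho N/4$. So on each two-dimensional face of the cube, either $h=0$ throughout or $h=\phi\circ S$ throughout. It therefore suffices to prove the bounds for $\phi\circ S$.

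We have $|\partial_aS|\le q$, and $\phi$ is $1$-Lipschitz on $[0,\infty)$. This bounds the first differences by $q$ and the second differences by $2q$. If no row of $HT$ involves both $a$ and $a'$, then the values of $S$ on a face in these two directions have the form $t$, $t+u$, $t+v$, $t+u+v$ with $|u|,|v|\le q$. Since $\phi'$ is $(2/N)$-Lipschitz, the second difference is then at most $2q^2/N$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:na}]
Let $Q(x)=\sum_{a<a'}\kappa_{aa'}x_ax_{a'}$, and define
\[
f(x)=\frac{h(x)-h(0)+2W|x|-Q(x)}{3W}.
\]
Clearly $f(0)=0$. By Claim \ref{clm:smooth}, $\partial_a\partial_{a'}f\le0$. Since $|\partial_ah|\le W$, and $0\le\partial_aQ\le W$ by \eqref{eq:rows}, we also have $0\le\partial_af\le1$. So $f$ is monotone and submodular with marginal values in $[0,1]$.

We next show that $h(X)$ is not concentrated. Given either value of $\theta$, Markov's inequality shows that $\dist(TX+\theta s,C)\le100\eta N$ with probability at least $0.99$. Suppose that this happens, and note that $100\eta<\rho/2$. If $\theta=0$, then (C1) gives $S(X)\le\beta N/100$, so $h(X)\ge0.98\beta^2N$. If $\theta=1$, then (C2) gives $\dist(TX,C)>\rho N/2$, so $h(X)=0$. Each of these two outcomes thus has probability at least $0.495$. As $0\le h\le\beta^2N$, the mean of $h(X)$ lies between $0.48\beta^2N$ and $0.51\beta^2N$. Hence each of the events
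\[
h(X)\ge\E h(X)+0.4\beta^2N\qquad\text{and}\qquad h(X)\le\E h(X)-0.4\beta^2N
\]
has probability at least $0.495$.

The remaining terms of $f$ have small variance. Negative association gives $\Var(|X|)\le n$. It also shows that monomials of $Q$ on disjoint pairs of indices have non-positive covariance, so
\[
\Var(Q(X))\le\sum_a\Bigl(\sum_{a'\ne a}\kappa_{aa'}\Bigr)^2\le W^2n .
\]
Since $n\le RN$, Chebyshev's inequality shows that $2W|X|-Q(X)$ is within $0.1\beta^2N$ of its mean except with probability $O(1/N)$. For large $N$, therefore, each of $f(X)-\mu$ and $\mu-f(X)$ is at least $0.3\beta^2N/(3W)$ with probability at least $0.49$. This proves the theorem with $c_0=\beta^2/(10WR)$. The values of $n$ are unbounded because $n\ge N$.
\end{proof}

\appendix
\section{Negative Association of the Urn Model}\label{app:urn}

We prove Lemma \ref{lem:urn} by Gaussian interpolation, the classical method for association properties of normal vectors \cite{Pitt,JP}. The additional point is that the permanent balls are decoupled at the same time as the Gaussian vector. This pays for the positive terms that arise when an urn is split between the two sides.

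Let $\omega,\tilde\omega$ be independent standard Gaussian vectors, and put $\omega_t=t\omega+\sqrt{1-t^2}\,\tilde\omega$. For bounded smooth functions $\varphi,\psi$ with bounded first and second derivatives, Gaussian integration by parts gives
\begin{equation}\label{eq:gauss}
\frac{d}{dt}\E[\varphi(\omega)\psi(\omega_t)]=\E\langle\nabla\varphi(\omega),\nabla\psi(\omega_t)\rangle\qquad(0<t<1).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:urn}]
Fix a partition $I\sqcup J$ of the bins and non-decreasing functions $g_1(X_I)$ and $g_2(X_J)$. We view them as non-decreasing functions of the load vector $\nu$, where $\nu_a$ is the number of balls in bin $a$. Take one indeterminate $z_a$ for each bin, and define a linear functional on polynomials by
\[
\Lambda\Bigl(\prod_az_a^{\nu_a}\Bigr)=g_1(\nu_I)\,g_2(\nu_J).
\]
Write $P\succeq P'$ if $P-P'$ has non-negative coefficients. For an urn $u$, viewed as a set of bins, put
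\[
A_u=\frac1{|u|}\sum_{a\in u\cap I}(z_a-1),\qquad B_u=\frac1{|u|}\sum_{a\in u\cap J}(z_a-1).
\]
A ball of urn $u$ that is present with probability $p$ has generating function $1+p(A_u+B_u)$. This polynomial, as well as $1+pA_u$ and $1+pB_u$, has non-negative coefficients. For $a\in I$, $a'\in J$ and any monomial $z^\nu$, the number $\Lambda((z_a-1)(z_{a'}-1)z^\nu)$ is an increment of $g_1$ times an increment of $g_2$. Hence
\begin{equation}\label{eq:pos}
\Lambda(A_uB_vP)\ge0\qquad\text{for all urns }u,v\text{ and all }P\succeq0 .
\end{equation}

\emph{The interpolation.} Let $L_u\in\{0,L\}$ be the number of permanent balls of $u$. For $t\in[0,1]$ and $\ell\in O_u$, put
\[
\Pi_u=t(1+A_u+B_u)+(1-t)(1+A_u)(1+B_u),\qquad U_\ell=1+p_\ell(\omega)A_u,\qquad V_\ell=1+p_\ell(\omega_t)B_u .
\]
All these polynomials have non-negative coefficients. Define
\[
P_t=\prod_u\Bigl(\Pi_u^{L_u}\prod_{\ell\in O_u}U_\ell V_\ell\Bigr),\qquad\Psi(t)=\E\Lambda(P_t).
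\]
The function $\Psi$ is continuous on $[0,1]$. At $t=0$, the polynomial $\E P_0$ is the product of the generating functions of $\nu_I$ and $\nu_J$, so $\Psi(0)=\E g_1\,\E g_2$. At $t=1$, the polynomial $P_1$ is obtained from the generating function of $\nu$ given $\omega$ by replacing the factor $1+p_\ell(A_u+B_u)$ of each optional ball with
\[
(1+p_\ell A_u)(1+p_\ell B_u)=1+p_\ell(A_u+B_u)+p_\ell^2A_uB_u .
\]
Making these replacements one at a time and using \eqref{eq:pos}, we get $\E[g_1g_2]\le\Psi(1)$. It remains to show that $\Psi'\le0$ on $(0,1)$.

\emph{The derivative.} We have $d\Pi_u/dt=-A_uB_u$. Applying \eqref{eq:gauss} to the coefficients of $\prod_\ell U_\ell$ and $\prod_\ell V_\ell$, we find
\[
\Psi'(t)=\E\Biggl[\,\sum_{u,v}\ \sum_{\ell\in O_u,\,\ell'\in O_v}\langle\nabla p_\ell(\omega),\nabla p_{\ell'}(\omega_t)\rangle\,\Lambda\Bigl(\frac{A_uB_vP_t}{U_\ell V_{\ell'}}\Bigr)-L\sum_{u:\,|u|>1}\Lambda\Bigl(\frac{A_uB_uP_t}{\Pi_u}\Bigr)\Biggr].
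\]
Each quotient simply omits the indicated factors from $P_t$. The terms with $u\ne v$ are non-positive by (i) and \eqref{eq:pos}. The terms with $u=v$ and $|u|=1$ vanish, since then $A_uB_u=0$.

Now fix an urn $u$ with $|u|>1$, and let $\ell,\ell'\in O_u$. Let $\bar A$ and $\bar B$ be $A_u$ and $B_u$ with their constant terms removed. Since all probabilities lie in $[\epsilon,1-\epsilon]$, we have $U_\ell\succeq\epsilon(1+\bar A)$ and $V_{\ell'}\succeq\epsilon(1+\bar B)$. On the other hand, both $1+A_u+B_u=\bar A+\bar B$ and $(1+A_u)(1+B_u)$ are $\preceq(1+\bar A)(1+\bar B)$. Hence $\Pi_u\preceq\epsilon^{-2}U_\ell V_{\ell'}$. Multiplying by $P_t/(\Pi_uU_\ell V_{\ell'})\succeq0$ and using \eqref{eq:pos}, we obtain
\[
0\le\Lambda\Bigl(\frac{A_uB_uP_t}{U_\ell V_{\ell'}}\Bigr)\le\epsilon^{-2}\,\Lambda\Bigl(\frac{A_uB_uP_t}{\Pi_u}\Bigr).
\]
By (ii) and the Cauchy--Schwarz inequality, $\sum_{\ell,\ell'\in O_u}|\langle\nabla p_\ell(\omega),\nabla p_{\ell'}(\omega_t)\rangle|\le\epsilon^2L$. So the terms of the first sum with $v=u$ add up to at most $L\,\Lambda(A_uB_uP_t/\Pi_u)$, which is cancelled by the second sum. Thus $\Psi'\le0$, and $\E[g_1g_2]\le\Psi(1)\le\Psi(0)=\E g_1\,\E g_2$.
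\end{proof}

\end{document}
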